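\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand\abs[1]{\left|#1\right|}
\newcommand\norm[1]{\left\lVert#1\right\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\xX}{\mathbf{x}}
\newcommand{\nN}{\mathbf{n}}
\newcommand{\hH}{\mathbf{H}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand\wt{e^{\frac{\abs{\xX}^2}{4}}}
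\DeclareMathOperator{\Div}{div}

\title[Flows coming out of cones]{On the Classification of Mean Curvature Flows Coming out of Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the mean curvature flows that come out of a smooth cone and have a smooth self-expander as a forward tangent flow, in every dimension and with no genericity assumption. In $\R^3$ this accounts for every smooth flow out of every smooth cone. In $\R^4,\dots,\R^7$ it does not: we construct smooth flows out of minimal cones whose curvature is not $O(t^{-1/2})$. We also find a stable self-expander from which a non-static ancient flow departs at a polynomial rate.
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and let $\cC\subset\R^{n+1}$ be a \emph{smooth cone}, that is, the cone over a closed embedded hypersurface of the unit sphere. A mean curvature flow (MCF) $\{\Sigma_t\}_{t\in(0,T)}$ \emph{comes out of} $\cC$ if $\cH^n\llcorner\Sigma_t\to\cH^n\llcorner\cC$ as $t\to0$. With $s=\log t$, the hypersurfaces $\tilde\Sigma_s=t^{-1/2}\Sigma_t$ form an ancient solution of the \emph{rescaled mean curvature flow} (RMCF)
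\begin{equation}\label{rmcf}
\Big(\frac{\partial\xX}{\partial s}\Big)^\perp=\vV:=\hH-\frac{\xX^\perp}{2}.
\end{equation}
Hypersurfaces with $\vV=0$ are \emph{self-expanders}. Following L.~Chen \cite{Chen}, we call a flow out of $\cC$ \emph{tame}, and say that it \emph{starts from} $\Sigma$, if $\tilde\Sigma_s$ converges in $C^\infty_\loc$ to a smooth self-expander $\Sigma$ as $s\to-\infty$. Two flows are identified if they agree for small $t$.

A cone can have many evolutions \cite{AIC,Hel}. Ilmanen \cite{IlmLect} predicted that there are then evolutions which are not self-similar, and Bernstein--Chen--Wang \cite{BCW} constructed monotone ones. Chen \cite{Chen} showed that a self-expander of index $I$ emits an $I$-parameter family of tame flows. He also proved that there are no others when $\cC$ is \emph{generic}, meaning that its self-expanders have no nontrivial Jacobi fields, and he expected this to fail for other cones. These results extend work of Choi--Mantoulidis \cite{CM} on compact critical points, where uniqueness requires integrability or a rate of convergence. More recently, J.~Chen \cite{JChen} showed that any connected asymptotically conical self-expander models a closed flow out of a conical singularity.

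Our first result removes genericity. Let $L$ be the stability operator of $\Sigma$, acting on $W=L^2(\Sigma,\wt)$, and let $E(v)$ be the expander entropy of the normal graph $\Sigma_v$ relative to $\Sigma$. Lyapunov--Schmidt reduction of $E$ gives a real analytic function $f$ near $0\in\ker L$; see Section \ref{prelim}. Given a vector field $X$ on a ball $B_\delta\subset\ker L$, write $z(s)$ for its orbit through $z=z(0)$, and put
\[
\cZ=\{z: z(s)\in B_\delta\text{ for all }s\le0,\text{ and }z(s)\to0\text{ as }s\to-\infty\}.
\]

\begin{thm}\label{main}
Let $\Sigma$ be a smooth self-expander of index $I\ge 0$, asymptotic to any smooth cone $\cC\subset\R^{n+1}$. There are $\delta>0$, a Lipschitz vector field $X$ on $B_\delta\subset\ker L$ with
\begin{equation}\label{field}
\abs{X(z)+\nabla f(z)}\le C\abs z\abs{\nabla f(z)},
\end{equation}
and functions $v_{z,a}$ on $\Sigma\times(-\infty,0]$, depending continuously on $(z,a)\in\cZ\times B^I_\delta$, with the following properties.
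\begin{enumerate}
\item The graphs of the $v_{z,a}$ are pairwise distinct tame flows starting from $\Sigma$.
\item Every tame flow starting from $\Sigma$ is, after a translation in $s$, one of them.
\item $\norm{v_{z,a}(s)-v_{z',a'}(s)}_W$ decays exponentially as $s\to-\infty$ if and only if $z=z'$. We have $v_{0,0}=0$. For $z\neq0$ and $s\ll0$, the norm $\norm{v_{z,a}(s)}_W$ is comparable to $\abs{z(s)}$, and $\abs{z(s)}\ge c/\abs s$.
\end{enumerate}
\end{thm}

The flows of \cite{Chen} converge exponentially, so they lie over $z=0$. We obtain the exact hypotheses under which the existence and uniqueness theorems of \cite{Chen} hold.

\begin{cor}\label{criteria}
Let $\Sigma$ be as in Theorem \ref{main}.
\begin{enumerate}
\item The $I$-parameter family $\{v_{0,a}\}$ contains every tame flow starting from $\Sigma$, up to translation in $s$, if and only if $f\ge0$ near $0$.
\item A non-static tame flow starts from $\Sigma$ if and only if $0$ is not a local minimum of $E$.
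\end{enumerate}
\end{cor}

The condition $f\ge0$ can fail, which confirms Chen's expectation.

\begin{thm}\label{slow}
For every $n\ge2$ there is a rotationally symmetric double cone in $\R^{n+1}$ with a connected \emph{stable} self-expander $\Sigma$ from which exactly one non-static tame flow starts, up to translation in $s$. Its graph function satisfies $\norm{v(s)}_W\asymp\abs s^{-1/(d-2)}$ for some odd integer $d\ge3$.
\end{thm}

It remains to decide which flows are tame. The next theorem is proved in \cite[Corollary 1.5]{Chen} for generic cones and $n\le6$.

\begin{thm}\label{tangent}
Let $\{\mu_t\}$ be a Brakke flow coming out of a smooth cone in $\R^{n+1}$. If its rescaling satisfies $\tilde\mu_{s_i}\to\cH^n\llcorner\Sigma$ for some $s_i\to-\infty$ and some smooth self-expander $\Sigma$, then the flow is tame.
\end{thm}

Write $\lambda[\cC]$ for the Colding--Minicozzi entropy.

\begin{thm}\label{lowdim}
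Suppose that $n=2$, or that $n=3$ and $\lambda[\cC]<\frac\pi2$. Then every smooth MCF coming out of $\cC$ is tame, and so is one of the flows of Theorem \ref{main}.
\end{thm}

In \cite[Corollaries 5.6 and 5.7]{Chen} the cone is generic, and for $n=2$ it also has entropy less than $2$. One might hope that smooth flows out of smooth cones are always tame. This is false.

\begin{thm}\label{wild}
Let $p,q\ge2$ with $p+q=n+1\le7$, and let $\cC$ be the minimal cone $\{(p-1)\abs y^2=(q-1)\abs x^2\}\subset\R^p\times\R^q$. There is a smooth MCF $\{\Sigma_t\}_{t\in(0,1]}$ coming out of $\cC$ with
\[
\lim_{t\to0}\ t\sup_{\Sigma_t}\abs A^2=\infty.
\]
In particular, it is not tame.
\end{thm}

\begin{rem}
For $p=q=2$ we have $\lambda[\cC]=\frac\pi2$, so the constant in Theorem \ref{lowdim} is sharp. We do not know whether non-tame smooth flows exist for $n\ge7$, and we do not classify the non-tame flows. Angenent--Daskalopoulos--\v Se\v sum \cite{ADS} constructed a type II smoothing in $\R^8$, but there the initial hypersurface is only asymptotic to a cone at its singular point.
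\end{rem}

\begin{rem}
Coming out of $\cC$ is part of our definition of tameness, and it is used in \cite[Proposition 3.1]{Chen} as well. It cannot be dropped: rescaling any smooth flow about a regular point gives an ancient RMCF that converges locally to a plane.
\end{rem}

Theorem \ref{main} is proved by the Lyapunov--Perron method for center manifolds and their unstable fibers; compare \cite{Mielke,CHT}. Choi--Hung \cite{CH1,CH2} showed that slowly converging solutions on compact manifolds are governed by a perturbed gradient flow of the reduced functional. Theorem \ref{tangent} uses Simon's method \cite{Sim83} and the relative entropy of Deruelle--Schulze \cite{DS} and Bernstein--Wang \cite{BWRel}. A \L ojasiewicz inequality for that entropy, due to Park--Wang, is announced in \cite{Chen}; we prove the version we need. The regularity argument in Theorem \ref{lowdim} is Ilmanen's argument for self-shrinkers \cite{Ilm95}. For Theorem \ref{wild} we prescribe the intersections of $\Sigma_1$ with $\cC$ by a degree argument, and use Sturm's theory to keep the flow smooth as their number tends to infinity.

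Section \ref{prelim} sets up the analysis, and Section \ref{classification} proves Theorem \ref{main} and Corollary \ref{criteria}. Theorems \ref{tangent} and \ref{lowdim} are proved in Section \ref{entropy}. Sections \ref{double} and \ref{nontame} contain the examples. The facts we need about symmetric self-expanders are in Appendix \ref{ode}.

\section{Preliminaries}\label{prelim}
\subsection{Notations}
Hypersurfaces are properly embedded. A self-expander $\Sigma$ is \emph{asymptotic} to $\cC$ if $\rho\Sigma\to\cC$ in $C^\infty_\loc(\R^{n+1}\setminus\{0\})$, with multiplicity one, as $\rho\to0$. Then $\abs{\nabla^jA}\le C_j(1+\abs\xX)^{-1-j}$, and $\Sigma$ has a uniform tubular neighborhood. We orient $A$ so that $\hH=(\operatorname{tr}A)\nN$; thus $\xX\cdot\nN=2\operatorname{tr}A$. We write $\Sigma_v=\{\xX+v\nN\}$.

\subsection{Brakke flows}
All Brakke flows are integral and unit-regular. In rescaled variables, Brakke's inequality for $0\le\phi\in C^1_c(\R^{n+1})$ reads
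\begin{equation}\label{brakke}
\int\phi\,\wt d\tilde\mu_s\Big|_{s_1}^{s_2}\le\int_{s_1}^{s_2}\!\!\int\big(-\phi\abs\vV^2+\vV\cdot D\phi\big)\wt d\tilde\mu_s\,ds.
\end{equation}
The following is a standard consequence of Huisken's monotonicity formula, pseudolocality \cite[Theorem 1.5 and Remark 1.6]{INS} and interior estimates \cite{EH}; see also \cite[Proposition 3.1]{Chen}.

\begin{prop}\label{pseudo}
A Brakke flow coming out of $\cC$ has entropy at most $\lambda[\cC]$, and hence bounded area ratios. For some $R$, outside $B_{R\sqrt t}$ it is a smooth multiplicity one normal graph over $\cC$ of a function $u$ with $\abs{\nabla^ju}\le C_jt\abs\xX^{-1-j}$ for all $j\geq0$.
\end{prop}

\subsection{Function spaces}
Fix a smooth self-expander $\Sigma$ asymptotic to $\cC$. Let $W^j$ be the space of functions, or tensors, whose first $j$ derivatives lie in $W=W^0$. Write $\norm\cdot_j$ for its norm and $\langle\cdot,\cdot\rangle$ for the inner product of $W$. Put
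\[
\Div_wY=\Div Y+\tfrac12\xX\cdot Y,\qquad\cL=\Div_w\nabla,\qquad L=\cL+\abs A^2-\tfrac12.
\]
By \cite[Lemma 4.1]{BWDeg}, $-L$ is self-adjoint on $W$ with domain $W^2$, and has an orthonormal basis of eigenfunctions $\phi_i$ with eigenvalues $\lambda_1\le\lambda_2\le\dots\to\infty$. Let $\Pi_-$ and $\Pi_0$ be the projections onto the negative eigenspace, which we identify with $\R^I$, and onto $\ker L$. Fix $\Lambda_0\ge1-\lambda_1$.

\begin{lem}\label{spaces}
\begin{enumerate}
\item $\Div_w:W^{j+1}\to W^j$ is bounded.
\item $W^j$ consists of the $v$ with $\sum_i(\lambda_i+\Lambda_0)^j\langle v,\phi_i\rangle^2<\infty$, and this sum is comparable to $\norm v_j^2$.
\item For $j>n$, $W^j$ embeds in $C^{\lfloor j/2\rfloor}(\Sigma)$ and is closed under products, with $\norm{vw}_j\le C\norm v_j\norm w_j$.
\end{enumerate}
\end{lem}
\begin{proof}
Integrating $\Div_w\xX^\top=n+\frac12\abs\xX^2$ against $\abs T^2$ gives $\norm{\abs\xX T}_0\le C\norm T_1$ for every tensor $T$. All derivatives of $\xX^\top$ are bounded, so (1) follows.

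The commutator $[\cL,\nabla^j]$ has order $j$. Its coefficients are formed from $\nabla\xX^\top$, $\mathrm{Rm}$, $\xX^\top*\mathrm{Rm}$ and their derivatives, so they are bounded. Integrating by parts twice gives $\norm{\nabla^2T}_0^2\le\norm{\cL T}_0^2+C\norm T_1^2$ for compactly supported $T$. Apply this to $\chi(\abs\xX/R)\nabla^jv$, where $\chi$ is a cutoff function, and note that $\cL\chi(\abs\xX/R)$ is bounded independently of $R$. We find that $v\in W^{j+2}$ if and only if $v\in W^{j+1}$ and $Lv\in W^j$, with the corresponding estimate. Since $W^1$ is the form domain of $L$, (2) follows by induction.

Part (3) follows from the unweighted Sobolev embedding and the Leibniz rule.
\end{proof}

From now on we use the Hilbert norms in (2), and we fix $k=n+4$.

\subsection{Graphs over self-expanders}
The weighted area element of $\Sigma_v$ is $F\wt$, where
\[
F=F(v,\nabla v)=\det(1-vA)\sqrt{1+\abs{(1-vA)^{-1}\nabla v}^2}\ e^{\frac v2\xX\cdot\nN+\frac{v^2}4}.
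\]
The self-expander equation says that $F-1$ has no linear term. Put
\[
E(v)=\int_\Sigma(F-1)\wt,\qquad\cG(v)=F_v-\Div_wF_{\nabla v},\qquad b(v)=\frac{1+\abs{(1-vA)^{-1}\nabla v}^2}{F}.
\]
The functions $F-1$, $F_v$, $F_{\nabla v}$ and $b-1$ are convergent power series in $v$, $vA$, $v\operatorname{tr}A$ and $\nabla v$ without constant term. By Lemma \ref{spaces}, on a small ball in $W^{k+2}$ the function $E$ and the maps $\cG$ and $b-1$ into $W^k$ are analytic. Moreover $dE(v)h=\langle\cG(v),h\rangle$ and $d\cG(0)=-L$.

Let $\nN_v$ be the normal of $\Sigma_v$. The first variation formula gives $\cG=-(\vV\cdot\nN_v)(\nN\cdot\nN_v)F$. So a family of graphs solves \eqref{rmcf} exactly when
\begin{equation}\label{pde}
\partial_sv=\cN(v):=-b(v)\cG(v)=Lv+Q(v).
\end{equation}
Since $F_{\nabla v}=O(\abs{\nabla v})$, when $\abs v+\abs{\nabla v}$ is small we have
\begin{equation}\label{pointwise}
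\abs{Q(v)}\le C(\abs v+\abs{\nabla v})\big(\abs v+(1+\abs\xX)\abs{\nabla v}+\abs{\nabla^2v}\big).
\end{equation}
For $v,w$ small in $W^{k+2}$ and $j\in\{0,k\}$,
\begin{equation}\label{lip}
\norm{Q(v)-Q(w)}_j\le C(\norm v_{k+2}+\norm w_{k+2})\norm{v-w}_{j+2},
\end{equation}
and the same holds with $\cG+L$ in place of $Q$. For $j=k$ this follows from analyticity. For $j=0$ it follows from Lemma \ref{spaces}(1), because the coefficients of the linearization at $v$ differ from those at $0$ by $O(\norm v_{C^2})$ in $C^1$.

\begin{prop}\label{decay}
Let $\{\mu_t\}$ be any Brakke flow coming out of $\cC$. There are $R_0$ and $C_j$, independent of $s$, such that outside a fixed ball $\tilde\mu_s$ is the graph over $\Sigma\setminus B_{R_0}$ of a function with $\abs{\nabla^jv}\le C_je^{-\abs\xX^2/6}$ for all $j\ge0$.
\end{prop}
\begin{proof}
Proposition \ref{pseudo} gives a graph with $\abs{\nabla^jv}\le C_j\abs\xX^{-1-j}$. By \eqref{pointwise}, $v$ solves a linear equation
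\[
\partial_sv=\cL v-\tfrac12v+O(\abs\xX^{-1})\nabla^2v+O(1)\nabla v+O(\abs\xX^{-1})v.
\]
For $\psi=e^{-\abs\xX^2/5}$ we have $\cL\psi=(-\frac1{25}\abs\xX^2+O(1))\psi$. Hence $\psi$ and $e^{-s/4}$ are supersolutions on $\Sigma\setminus B_{R_0}$ if $R_0$ is large. The maximum principle gives $\abs v\le C\psi+Ce^{-(s-s_0)/4}$ for $s\ge s_0$, with $C$ independent of $s_0$. Let $s_0\to-\infty$, and interpolate on unit balls with the bounds for higher derivatives.
\end{proof}

Since $\frac26>\frac14$, smooth local convergence of time slices to $\Sigma$ implies that they are eventually entire graphs, converging to $0$ in every $W^j$.

\subsection{The reduced functional}
By the analytic implicit function theorem, for each small $z\in\ker L$ there is a unique small $\Psi(z)\in W^{k+2}$ with $\Pi_0\Psi(z)=z$ and $\cG(\Psi(z))\in\ker L$. The \emph{reduced functional} is the analytic function $f=E\circ\Psi$. It satisfies $\nabla f(z)=\cG(\Psi(z))=O(\abs z^2)$. By \L ojasiewicz's inequality there is $\theta\in(0,\frac12]$ with
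\begin{equation}\label{loj}
\abs f^{1-\theta}\le C\abs{\nabla f}\quad\text{near }0.
\end{equation}

\begin{lem}\label{LS}
If $v$ is small in $W^{k+2}$ and $z=\Pi_0v$, then
\[
\abs{\Pi_0\cG(v)-\nabla f(z)}\le C\norm v_{k+2}\norm{\cG(v)}_0,\qquad\abs{E(v)}^{1-\theta}\le C\norm{\cG(v)}_0.
\]
\end{lem}
\begin{proof}
The function $h=v-\Psi(z)$ is orthogonal to $\ker L$. By \eqref{lip},
\[
\norm{\cG(v)-\nabla f(z)+Lh}_0\le C\norm v_{k+2}\norm h_2.
\]
Projecting onto $(\ker L)^\perp$ gives $\norm h_2\le C\norm{\cG(v)}_0$. Projecting onto $\ker L$ then gives the first estimate. On the segment from $\Psi(z)$ to $v$ we therefore have $\norm\cG_0\le C\norm{\cG(v)}_0$, so $\abs{E(v)-f(z)}\le C\norm{\cG(v)}_0^2$. Combine this with \eqref{loj}.
\end{proof}

\section{Classification of tame ancient flows}\label{classification}
Let $P$ be the nearest point retraction of $W^{k+2}$ onto its closed ball of small radius $\rho$, and put $\tilde Q=Q\circ P$. By \eqref{lip}, $\tilde Q:W^{k+2}\to W^k$ is globally Lipschitz with constant $\eps=C\rho$. We first study
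\begin{equation}\label{modified}
v'=Lv+\tilde Q(v),\qquad v\in L^2_\loc(W^{k+2})\cap H^1_\loc(W^k)\subset C^0(W^{k+1}).
\end{equation}

\begin{lem}\label{smoothing}
Solutions of \eqref{modified} are unique forward in time. An ancient solution is continuous into $W^{k+2}$, and $\norm{v(s)}_{k+2}\le C\norm v_{L^2(s-3,s;W^k)}$.
\end{lem}
\begin{proof}
The difference $u$ of two solutions satisfies
\[
\tfrac12\tfrac d{ds}\norm u_{k+1}^2\le-(1-\eps)\norm u_{k+2}^2+\Lambda_0\norm u_{k+1}^2,
\]
which gives uniqueness. Multiply by the square of a cutoff function of $s$ and use $\norm u_{k+1}^2\le\norm u_{k+2}\norm u_k$. This yields
\[
\norm u_{L^2(s-1,s;W^{k+2})}\le C\norm u_{L^2(s-2,s;W^k)}.
\]
Apply this to difference quotients of $v$ in $s$, then use the equation, and then apply it to $u=v$:
\[
\norm{v'}_{L^2(s-1,s;W^{k+2})}\le C\norm{v'}_{L^2(s-2,s;W^k)}\le C\norm v_{L^2(s-2,s;W^{k+2})}\le C\norm v_{L^2(s-3,s;W^k)}.
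\]
So $v\in H^1_\loc(W^{k+2})$, and the estimate follows.
\end{proof}

Fix $\gamma>0$ with $2\gamma\le\abs{\lambda_i}$ whenever $\lambda_i\neq0$. We use three choices of a time interval, a weight $\omega$, and data:
\begin{enumerate}[label=(\alph*)]
\item the interval $\R$ and $\omega=e^{-\gamma\abs s}$, with $\Pi_0u(0)$ prescribed;
\item the interval $(-\infty,0]$ and $\omega=e^{-\gamma s}$, with $\Pi_-u(0)$ prescribed;
\item the interval $\R$ and $\omega=e^{-\gamma s}$, with nothing prescribed.
\end{enumerate}

\begin{lem}\label{linear}
In each case, if $\omega h\in L^2(W^k)$, then $u'=Lu+h$ has a unique solution with the given data and with $\omega u\in L^2(W^{k+2})$. It satisfies
\[
\norm{\omega u}_{L^2(W^{k+2})}+\sup_s\omega\norm u_{k+1}\le C\big(\abs{\mathrm{data}}+\norm{\omega h}_{L^2(W^k)}\big).
\]
\end{lem}
\begin{proof}
We solve $u_i'=-\lambda_iu_i+h_i$ for the Fourier coefficients. The function $\omega e^{-\lambda_is}$ lies in $L^2$ exactly for the prescribed modes. This gives uniqueness and reduces us to zero data.

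For the prescribed modes, integrate from $0$. For the negative modes in (a) and (c), integrate from $+\infty$. For all other modes, integrate from $-\infty$. In each case $\omega\abs{u_i}$ is bounded by the convolution of $\omega\abs{h_i}$ with $e^{-c(1+\abs{\lambda_i})\abs s}$. Young's inequality gives $(1+\abs{\lambda_i})\norm{\omega u_i}_{L^2}\le C\norm{\omega h_i}_{L^2}$, and summing bounds the first term. The equation then bounds $\omega u'$ in $L^2(W^k)$, and the second term is bounded by the trace inequality.
\end{proof}

Fix $\rho$ so small that $C\eps<\frac12$. The contraction mapping theorem now gives two families of solutions of \eqref{modified}.

By (a), for each $z\in\ker L$ there is a unique solution $c_z$ on $\R$ with $e^{-\gamma\abs s}c_z\in L^2(W^{k+2})$ and $\Pi_0c_z(0)=z$. It is Lipschitz in $z$ in the norms of Lemma \ref{linear}, and $c_0=0$. Put $h(z)=c_z(0)$ and $z(s)=\Pi_0c_z(s)$. Uniqueness gives $c_z(s+\cdot)=c_{z(s)}$, so $c_z(s)=h(z(s))$. The map $h$ is Lipschitz into $W^{k+1}$, and $\norm{h(z)}_{k+2}\le C\abs z$ by Lemma \ref{smoothing}.

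Next apply (b) to $u'=Lu+\tilde Q(c_z+u)-\tilde Q(c_z)$. For each $a\in\R^I$ there is a unique solution $v_{z,a}=c_z+u$ on $(-\infty,0]$ with $e^{-\gamma s}u\in L^2(W^{k+2})$ and $\Pi_-u(0)=a$. It satisfies
\begin{equation}\label{fiber}
\norm{v_{z,a}(s)-h(z(s))}_{k+1}\le C\abs ae^{\gamma s}.
\end{equation}
The function $u$ is Lipschitz in $a$. It is continuous in $z$ by dominated convergence, because the nonlinear term is bounded by $\eps\norm u_{k+2}$. By uniqueness, for $\tau\le0$,
\begin{equation}\label{shift}
v_{z,a}(\tau+\cdot)=v_{z(\tau),\,\Pi_-u(\tau)}.
\end{equation}

\begin{prop}\label{shadow}
Every solution $v$ of \eqref{modified} on $(-\infty,0]$ that is bounded in $W^{k+2}$ equals some $v_{z,a}$.
\end{prop}
\begin{proof}
Let $\bar v=\zeta(s)v$, where $\zeta=1$ for $s\le-1$ and $\zeta=0$ for $s\ge0$. The error $e=L\bar v+\tilde Q(\bar v)-\bar v'$ is supported in $[-1,0]$. By (c) and the contraction mapping theorem, the equation
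\[
u'=Lu+\tilde Q(\bar v+u)-\tilde Q(\bar v)+e
\]
has a solution with $e^{-\gamma s}u\in L^2(\R;W^{k+2})$. Then $\bar v+u$ solves \eqref{modified} on $\R$ and lies in the class (a), so it is some $c_z$. Since $v-c_z=-u$ for $s\le-1$, uniqueness in (b) shows that $v=v_{z,a}$ with $a=\Pi_-(v-c_z)(0)$.
\end{proof}

\begin{prop}\label{vectorfield}
For small $z$, the curve $z(s)$ is an orbit of $X(z)=\Pi_0Q(h(z))$. This vector field satisfies \eqref{field} and
\begin{equation}\label{Xlip}
\abs{X(z)-X(z')}\le C(\abs z+\abs{z'})\abs{z-z'}.
\end{equation}
\end{prop}
\begin{proof}
For small $z$ we have $\tilde Q=Q$ at $h(z)$. The first claim follows by projecting \eqref{modified}, and \eqref{Xlip} follows from \eqref{lip} with $j=0$.

The curve $c_z(s)=h(z(s))$ is $C^1$ in $W$ and $h$ is Lipschitz, so
\[
\norm{\cN(h(z))}_0=\norm{c_z'(0)}_0\le C\abs{X(z)}.
\]
Now $\cN=-b\,\cG$ with $\abs{b-1}\le C\abs z$. Hence $\norm{\cG(h(z))}_0\le C\abs{X(z)}$ and $\abs{X(z)+\Pi_0\cG(h(z))}\le C\abs z\abs{X(z)}$. Lemma \ref{LS} gives $\abs{X+\nabla f}\le C\abs z\abs X$, which implies \eqref{field} for small $z$.
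\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta$ small and $(z,a)\in\cZ\times B^I_\delta$. By \eqref{fiber} and Lemma \ref{smoothing}, $\norm{v_{z,a}(s)}_{k+2}$ is less than $\rho$ and tends to $0$ as $s\to-\infty$. So $v_{z,a}$ is a classical solution of \eqref{pde}. By interior regularity it is smooth and tends to $0$ in $C^\infty_\loc$. It also tends to $0$ in $C^1(\Sigma)$, so the corresponding MCF comes out of $\cC$. Thus it is tame.

If $z=z'$, the difference in (3) decays exponentially by \eqref{fiber}. Conversely, if the difference decays exponentially, then so does $z(s)-z'(s)$. Both orbits tend to $0$, so the Lipschitz constant in \eqref{Xlip} is eventually smaller than the rate of decay. Gronwall's inequality forces $z=z'$. Since $\abs X\le C\abs z^2$, a nonzero orbit in $\cZ$ satisfies $\abs{z(s)}\ge c/\abs s$ for $s\ll0$. With \eqref{fiber}, this proves (3).

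If $v_{z,a}$ and $v_{z',a'}$ agree near $-\infty$, then $z=z'$ by (3), and $a=a'$ by forward uniqueness. This completes (1).

Finally, by Proposition \ref{decay}, any tame flow starting from $\Sigma$ is an entire graph for $s\ll0$, with $\norm{v(s)}_{k+2}\to0$. After a translation it solves \eqref{modified} on $(-\infty,0]$. By Proposition \ref{shadow} it equals some $v_{z,a}$, and $z(s)\to0$ by \eqref{fiber}. A further translation and \eqref{shift} place the parameters in $\cZ\times B^I_\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{criteria}]
By \eqref{field}, orbits in $B_\delta$ satisfy $\frac d{ds}f\le-\frac12\abs{\nabla f}^2$ and $\abs{z'}\le2\abs{\nabla f}$. So $f<0$ along every nonzero orbit in $\cZ$. Thus $\cZ=\{0\}$ if $f\ge0$ near $0$.

Conversely, suppose that $z_j\to0$ and $f(z_j)<0$. By \eqref{loj}, $\abs{\nabla f}$ is bounded below along the forward orbit of $z_j$. This orbit therefore reaches $\partial B_{\delta/2}$ at a first time $T_j$, and $T_j\to\infty$ because $X$ is Lipschitz and $X(0)=0$. Also $\frac d{ds}\abs f^\theta\ge c\abs{z'}$ along it, so
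\[
\abs{z_j(s)}\le\abs{z_j}+C\abs{f(z_j(s))}^\theta\qquad(0\le s\le T_j).
\]
Let $z$ be a limit point of $z_j(T_j)$. Its backward orbit stays in $\bar B_{\delta/2}$ and satisfies $\abs{z(s)}\le C\abs{f(z(s))}^\theta$. Since $f$ is bounded and monotone along this orbit, $\nabla f\to0$ along a sequence $s\to-\infty$. So $f(z(s))\to0$ by \eqref{loj}, and $0\neq z\in\cZ$. This proves (1).

Hence a non-static tame flow exists exactly when $I>0$ or $f$ takes negative values arbitrarily near $0$. In either case $0$ is not a local minimum of $E$ in $W^{k+2}$. If $I=0$ and $h\perp\ker L$, then for small $v$,
\[
d^2E(v)[h,h]\ge-\langle Lh,h\rangle-C\norm v_{k+2}\norm h_1^2\ge0.
\]
It follows that $E(v)\ge f(\Pi_0v)$, which proves (2).
\end{proof}

\section{Relative expander entropy and tangent flows}\label{entropy}
Let $\{\mu_t\}$ come out of $\cC$, and let $\Sigma$ be any smooth self-expander asymptotic to $\cC$. For large $R$ choose a cutoff function $\chi_R$ equal to $1$ on $B_R$ and to $0$ outside $B_{R+3}$, with $\abs{D\chi_R}\le C$, which is constant along the normal segments of length one centered on $\Sigma$. Put
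\[
\cE_R(s)=\int\chi_R\wt d\tilde\mu_s-\int_\Sigma\chi_R\wt.
\]
The next statement is the forward monotonicity formula of \cite{BWRel}. Proposition \ref{decay} replaces the trapping hypothesis used there.

\begin{prop}\label{monotone}
As $R\to\infty$, $\cE_R$ converges uniformly in $s$ to a bounded function $\cE$. It equals $E(v)$ when $\tilde\mu_s$ is a small entire graph, and for $s_1\le s_2$,
\[
\cE(s_2)+\int_{s_1}^{s_2}\!\!\int\abs\vV^2\wt d\tilde\mu_s\,ds\le\cE(s_1).
\]
\end{prop}
\begin{proof}
For large $R$ and $R'$ we have $\cE_{R'}-\cE_R=\int_\Sigma(\chi_{R'}-\chi_R)(F-1)\wt$, and $\abs{F-1}\le Ce^{-\abs\xX^2/3}$ by Proposition \ref{decay}. Each $\cE_R$ is bounded by Proposition \ref{pseudo}. This proves the first claims.

Now use \eqref{brakke} with $\phi=\chi_R$. Since $D\chi_R\cdot\nN=0$, we have $\abs{\vV\cdot D\chi_R}\le C\abs\vV\abs{\nabla v}\le C\abs\xX e^{-\abs\xX^2/3}$. So the error term vanishes as $R\to\infty$.
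\end{proof}

For $n\le6$ every smooth cone has a smooth self-expander asymptotic to it \cite[Theorem 8.21]{CCMS}. Hence:

\begin{cor}\label{dissipation}
If $n\le6$, every flow out of a smooth cone satisfies $\int_{-\infty}^{s_0}\int\abs\vV^2\wt d\tilde\mu_s\,ds<\infty$ for each $s_0<\log T$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{tangent}]
By Proposition \ref{pseudo}, $\Sigma$ is asymptotic to $\cC$. We have $\cE(s_i)\to0$, so $\cE\le0$ and $\cE(s)\to0$ as $s\to-\infty$.

\emph{Step 1.} Let $\sigma_i\to-\infty$ be any sequence with $\tilde\mu_{\sigma_i}\to\cH^n\llcorner\Sigma$. We claim that on $[\sigma_i+\frac14,\sigma_i+3]$ the flow is eventually an entire graph, converging to $0$ in every $W^j$.

The integral of $\abs\vV^2\wt$ over the times $[\sigma_i,\sigma_i+4]$ tends to $0$. By \eqref{brakke} and the Cauchy--Schwarz inequality, any limit $\bar\mu$ of $\tilde\mu_{\sigma_i+\sigma}$, with $0\le\sigma\le4$, satisfies $\bar\mu\le\cH^n\llcorner\Sigma$. Since $\cE(\sigma_i+\sigma)\to0$ and $\cE_R\to\cE$ uniformly, equality holds. Brakke's regularity theorem (see \cite{Whi05}) makes the convergence locally smooth for $0<\sigma<4$. Proposition \ref{decay} now gives the claim.

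\emph{Step 2.} Fix a small $\rho>0$. Let $S_i$ be the supremum of all $S$ such that on $[s_i+1,S]$ the flow is an entire smooth graph with $\norm v_{k+2}<\rho$. By Step 1, $S_i\ge s_i+3$ for large $i$. On $[s_i+1,S_i)$, equation \eqref{pde} and Lemma \ref{LS} give
\[
\frac d{ds}\abs\cE^\theta=\theta\abs\cE^{\theta-1}\langle b\,\cG,\cG\rangle\ge c\norm{\partial_sv}_0
\]
wherever $\cE<0$. While $\cE=0$ the flow is static.

Suppose that $S_i\to-\infty$ along a subsequence. Then
\[
\norm{v(S_i-1)}_0\le\norm{v(s_i+1)}_0+C\abs{\cE(S_i-1)}^\theta\to0.
\]
By interpolation, $v(S_i-1)\to0$ in $C^1$. Step 1 with $\sigma_i=S_i-1$ contradicts the definition of $S_i$.

So the $S_i$ are bounded below, and $\norm{v(s)}_{k+2}<\rho$ for all $s\ll0$. As $\rho$ is arbitrary, $v(s)\to0$, and the convergence is smooth by Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lowdim}]
By Corollary \ref{dissipation} there are $s_i\to-\infty$ such that $M_i=\tilde\Sigma_{s_i}$ satisfies $\int_{M_i}\abs\vV^2\wt\to0$. A subsequence converges to an integral varifold $\mu$ that is stationary for the weighted area. Outside some ball $B_R$ the convergence is smooth, with multiplicity one. By Theorem \ref{tangent} it suffices to show that $\mu$ is smooth with multiplicity one. We use White's theorem \cite{Whi09} that, when first variations are locally bounded, varifold convergence of cycles implies convergence of the associated mod $2$ flat chains.

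Let $n=3$; here we argue as in \cite[Corollary 5.7]{Chen}. The iterated tangent cones of $\mu$ are mod $2$ cycles of density less than $\frac\pi2$. One that splits off $\R^2$ consists of an even number, less than $\pi$, of half-hyperplanes, so it is a hyperplane. One that splits off $\R$ then has a great circle as the link of its cross-section, so it is a hyperplane too. Hence the link of any tangent cone is a smooth embedded minimal surface in $\mathbb S^3$ of area less than $2\pi^2$. It is an equator by \cite[Theorem B]{MN}, and Allard's theorem applies.

Let $n=2$; here we follow \cite{Ilm95}. The flow is smooth, so for large $R$ the surfaces $M_i\cap B_R$ are all diffeomorphic. Their boundaries are smoothly controlled and $\int_{M_i\cap B_R}\abs\hH^2\le C$. Gauss--Bonnet gives $\int_{M_i\cap B_R}\abs A^2\le C$.

We recall Simon's lemma \cite[Lemma 2.1]{Sim93}. Given $\beta,\eta>0$ there is $\eps>0$ with the following property. Suppose that a surface through $x$, without boundary in $B_\varrho(x)$, has area at most $\beta\varrho^2$ and $\int\abs A^2\le\eps$ in that ball. Then for some $\sigma\in(\varrho/4,\varrho/2)$ it meets $B_\sigma(x)$ in at most $C\beta$ disjoint discs. Each disc lies in the union of a graph of gradient at most $\eta$ and of sets whose diameters add up to at most $\eta\varrho$.

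After passing to a subsequence, the lemma applies to $M_i$ in small balls about each point of $\operatorname{supp}\mu$ outside a finite set $S$. By the area ratio bound, each disc has area at most $(1+C\eta)\pi(\varrho/8)^2$ in any ball of radius $\varrho/8$. For small $\eta$ and $\varrho$, Allard's theorem shows that near $x$ each sequence of discs converges to a smooth self-expander with multiplicity one, or disappears. The convergence also holds for mod $2$ chains, and in the Hausdorff sense by the monotonicity formula with $L^2$ mean curvature.

If two limit sheets met without coinciding locally, they would cross transversally somewhere. Take a small generic planar square cutting both sheets near the crossing. By mod $2$ convergence, the two approximating discs would contain arcs joining the two pairs of opposite sides of the square. These arcs intersect, contradicting the embeddedness of $M_i$. So $\operatorname{supp}\mu\setminus S$ is a smooth embedded self-expander. It has locally finite total curvature by lower semicontinuity \cite{Hut}.

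Let $x_0\in S$. The small total curvature estimate of Choi--Schoen \cite{CS} gives $\abs A=o(\abs{\xX-x_0}^{-1})$. So blow-ups at $x_0$ converge smoothly, away from the origin, to planes with multiplicity. A small punctured ball therefore meets $\operatorname{supp}\mu$ in finitely many embedded annuli, each of density one at $x_0$. Each extends smoothly across $x_0$ by Allard's theorem, and by the strong maximum principle there is only one.

Thus $\operatorname{supp}\mu$ is smooth. Since $\Delta\abs\xX^2>0$ on a self-expander, every component leaves $B_R$. By the constancy theorem the multiplicity is one.
\end{proof}

\section{Slow flows from double cones}\label{double}
Let $p\ge1$, $q\ge2$ and $p+q=n+1$. A positive even function $u(r)$ is the \emph{profile} of the hypersurface $\{\abs y=u(\abs x)\}\subset\R^p\times\R^q$. For profiles, MCF becomes
\begin{equation}\label{profile}
u_t=\frac{u_{rr}}{1+u_r^2}+\frac{p-1}ru_r-\frac{q-1}u.
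\end{equation}
Self-expanders $\Sigma_a$ correspond to the solutions $U=U_a$ of
\begin{equation}\label{shoot}
\frac{U''}{1+U'^2}+\frac{p-1}rU'-\frac{q-1}U=\frac{U-rU'}2,\qquad U(0)=a>0,\quad U'(0)=0.
\end{equation}
Let $m(a)$ be the slope of $U_a$ at infinity; see Lemma \ref{odelemma}.

\begin{proof}[Proof of Theorem \ref{slow}]
Take $p=1$. By Lemma \ref{odelemma}, $m$ attains a positive minimum $m_*$, which is the slope of the critical cone of \cite{AIC,Hel}. Let $a_*$ be the smallest minimizer. Let $\Sigma=\Sigma_{a_*}$, with $\nN$ pointing away from the axis. Call a function on $\Sigma$ \emph{invariant} if it is invariant under $O(1)\times O(n)$.

\emph{Claim: no small invariant $v\in W^{k+2}$ has $\cN(v)>0$ everywhere.} Otherwise, the profile $u$ of $\Sigma_v$ satisfies $u'>0$ for $r>0$, $u-m_*r\to0$, and
\[
\frac{u''}{1+u'^2}>\frac{n-1}u+\frac{u-ru'}2.
\]
Put $a=u(0)$ and consider the difference of inverse functions $U_a^{-1}-u^{-1}$ on $[a,\infty)$. It vanishes at $a$, and it is positive nearby because $u''(0)>U_a''(0)$. Its upper limit at infinity is at most $0$ because $m(a)\ge m_*$. At a positive maximum we obtain $r_1>r_2>0$ with
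\[
U_a(r_1)=u(r_2),\qquad U_a'(r_1)=u'(r_2)=P>0,\qquad u''(r_2)\le U_a''(r_1).
\]
But subtracting \eqref{shoot} from the inequality for $u$ gives $u''(r_2)-U_a''(r_1)>\frac12(1+P^2)(r_1-r_2)P>0$. This proves the claim.

If $\ker L$ contained no nonzero invariant function, the inverse function theorem on invariant functions would solve $\cG(v)=-\eps\phi_1$ with $\phi_1>0$ and $\eps>0$ small. This contradicts the claim. So there is an invariant $\phi\in\ker L$ with $\norm\phi_0=1$. By ODE uniqueness we may assume $\phi>0$ at $r=0$.

The function $\eta=-\nN\cdot e_1$ is positive on $\{x>0\}$, has a positive limit at infinity, and satisfies $L\eta=-\frac12\eta$. So $g=\phi/\eta$ tends to $0$ at infinity and solves
\[
\cL g+2\nabla\log\eta\cdot\nabla g-\tfrac12g=0.
\]
If $\phi$ vanished at some $r_0>0$, the maximum principle would give $\phi=0$ for $r\ge r_0$, which is impossible. So $\phi>0$. Hence $\lambda_1=0$, $I=0$ and $\ker L=\R\phi$.

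By uniqueness $\Psi(z\phi)$ is invariant, and $\cG(\Psi(z\phi))=f'(z)\phi$. The claim gives $f'\ge0$. If $f'$ vanished identically, the graphs with small $z<0$ would be self-expanders $\Sigma_a$ with $a<a_*$ and $m(a)=m_*$, contrary to the choice of $a_*$. So $f=cz^d+O(z^{d+1})$ with $c>0$ and $d\ge3$ odd. By \eqref{field}, $\cZ=(-\delta,0]$, and its nonzero points form one orbit with $\abs{z(s)}\asymp\abs s^{-1/(d-2)}$. Now apply Theorem \ref{main} and \eqref{shift}.
\end{proof}

\section{Mean curvature flows that are not tame}\label{nontame}
Let $p,q$ be as in Theorem \ref{wild}, and put $\kappa=\sqrt{(q-1)/(p-1)}$, so that $\cC$ has profile $\kappa r$. By Lemma \ref{odelemma}, $m$ is bounded below by a positive constant and bounded above on $(0,\sqrt{2p}\,\kappa]$. So we can fix $M>1$, with $\Lambda:=2\kappa^2M^2>8$, such that
\begin{equation}\label{M}
m(a)\neq\kappa/M\text{ for all }a,\qquad\text{and}\qquad m(a)=\kappa M\implies U_a>\kappa r.
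\end{equation}
The same lemma gives $a_j\to0$ with $m(a_j)=\kappa$. For $t\geq\tau$ define the delayed self-expanders
\[
\Gamma_{j,\tau}(r,t)=\sqrt{t-\tau}\,U_{a_j}\big(r/\sqrt{t-\tau}\big),\qquad\Gamma_{j,\tau}(r,\tau)=\kappa r.
\]

For a solution $u$ of \eqref{profile} we write $w=u-\kappa r$. It satisfies
\begin{equation}\label{weq}
w_t=\frac{w_{rr}}{1+u_r^2}+\frac{p-1}rw_r+\frac{q-1}{\kappa ru}w.
\end{equation}
Call a continuous function $u$ on $[0,\infty)\times[0,T]$ \emph{admissible} if $w$ is bounded and, for $t>0$, $u$ is a smooth, even, positive solution of \eqref{profile} with
\begin{equation}\label{grad}
0\le uu_r\le\Lambda(r+\sqrt t).
\end{equation}
This class is invariant under parabolic rescaling.

By comparison with spheres, the profile at time $t'>t$ lies within distance $\sqrt{2n(t'-t)}$ of the profile at time $t$. Together with \eqref{grad}, this shows that admissible solutions with $w(\cdot,0)$ uniformly bounded are precompact in $C^0_\loc$. Where a limit is positive and $t>0$, the gradients are locally bounded. There the convergence is smooth \cite{LSU} and the limit is analytic in $r$ \cite{Fri}.

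If $u(\cdot,0)=\kappa'r$, the same estimates give smooth convergence to the initial data away from $r=0$. The profiles are monotone, so no area concentrates at the origin. Thus $u$ defines a smooth MCF coming out of the cone of slope $\kappa'$.

\subsection{A priori estimates}
The first lemma is classical Sturm theory \cite{Mat,Ang}. We include the proof because of the singular coefficients.

\begin{lem}\label{sturm}
Let $u$ be admissible, let $u(0,\tau)>0$, and let $\tau\le t_1<t_2$. Let $d$ be $w$ or $u-\Gamma_{j,\tau}$.
\begin{enumerate}
\item Suppose that $d(\cdot,t_2)$ has alternating signs at $x_1<\dots<x_N$. Then there are $y_1<\dots<y_N$, and paths in $[0,\infty)\times[t_1,t_2]$ from $(x_i,t_2)$ to $(y_i,t_1)$ along which $d\neq0$.
\item The number of zeros of $w(\cdot,t_2)$, with multiplicity, is at most the number of sign changes of $w(\cdot,t_1)$.
\end{enumerate}
\end{lem}
\begin{proof}
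The function $u-\Gamma_{j,\tau}$ is bounded and solves
\[
d_t=\frac{d_{rr}}{1+u_r^2}+\frac{p-1}rd_r+b_1d_r+b_0d,\qquad\abs{b_1}+\abs{b_0}\le\frac C{\sqrt{t-\tau}}.
\]
Suppose that a component of $\{d\neq0\}$ in $[0,\infty)\times[t_1,t_2]$ missed $\{t=t_1\}$. On it we could bound $\abs d$ by the supersolution $\eps(1+r^2)e^{C'\sqrt{t-\tau}}$ for every $\eps>0$, which is absurd.

The function $w$ is positive near $\{r=0\}$. The component containing this axis reaches $t_1$. On the other components, the same argument applies to \eqref{weq}.

So the paths exist. Paths of opposite sign are disjoint, so they arrive in the same order. This proves (1).

The zeros of $w(\cdot,t_2)$ have finite order, by analyticity. At a zero of order $\nu$, the parabolic Taylor expansion of $w$ begins with a caloric polynomial of degree $\nu$. At earlier times this is a Hermite polynomial, with $\nu$ simple real roots. So $w$ changes sign $\nu$ times nearby just before $t_2$, and (2) follows from (1).
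\end{proof}

The next estimate is the key one. It says that a solution which keeps its intersections with $\cC$ cannot be late in leaving the vertex.

\begin{prop}\label{tip}
Let $N\ge1$. Let $u^l\to u$ in $C^0_\loc$, where the $u^l$ are admissible on $[0,1]$ and the $w^l$ are uniformly bounded. Suppose that each $w^l(\cdot,t)$ changes sign at most $N$ times. Suppose also that $(-1)^iw(\cdot,1)\ge0$ on $J_i$, for some nonempty open intervals $J_0<\dots<J_{N-1}$. Then $u(0,t)\ge c\sqrt t$ for some $c>0$. In particular, $u$ is admissible.
\end{prop}
\begin{proof}
First, $w(\cdot,1)\not\equiv0$. Otherwise, choose $j$ so that $U_{a_j}-\kappa r$ changes sign more than $N$ times. For large $l$ and small $\tau>0$, so does $u^l-\Gamma_{j,\tau}$ at time $1$. By Lemma \ref{sturm}, so does $w^l(\cdot,\tau)$, a contradiction.

The function $u(\cdot,1)$ is continuous, nondecreasing, and analytic where it is positive. Hence $w(\cdot,1)$ vanishes on no interval. Choose $x_i\in J_i$ with $(-1)^iw(x_i,1)>0$. Since $U_{a_j}\to\kappa r$, we can fix $j$ so that $d=u^l-\Gamma_{j,\tau}$ satisfies $(-1)^id(x_i,1)>0$ for all $i$, all large $l$ and all small $\tau>0$.

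Suppose that $d(0,t)<0$ for some $t\in(\tau,1]$. By Lemma \ref{sturm}, $d(\cdot,t)$ takes $N$ alternating signs beginning with $+$. Adding the point $r=0$, it takes $N+1$ alternating signs beginning with $-$. By Lemma \ref{sturm} again, so does $d(\cdot,\tau)=w^l(\cdot,\tau)$. But $w^l(0,\tau)>0$, so $w^l(\cdot,\tau)$ changes sign at least $N+1$ times. This is a contradiction.

Hence $u^l(0,t)\ge a_j\sqrt{t-\tau}$. Let $l\to\infty$ and $\tau\to0$.
\end{proof}

\begin{lem}\label{blowup}
Let $u$ be a smooth positive solution of \eqref{profile} and \eqref{grad} for small $t>0$, with initial data $\kappa'r$ for some $\kappa'>0$. If $\limsup_{t\to0}t^{-1/2}u(0,t)>0$, then along some sequence $t\to0$ the profiles $t^{-1/2}u(\sqrt t\,\cdot,t)$ converge locally smoothly to some $U_a$ with $m(a)=\kappa'$.
\end{lem}
\begin{proof}
Let $u(0,t_l)\ge c\sqrt{t_l}$ with $t_l\to0$. Since $u_{rr}(0,t)\ge0$, we have $\frac d{dt}u(0,t)^2\ge-2(q-1)$. So the rescalings by $\sqrt{t_l}$ subconverge smoothly on a time interval $(1,1+c')$. The limit is self-similar by Corollary \ref{dissipation}. Its slope is $\kappa'$ because $\abs{u-\kappa'r}\le C\sqrt t$.
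\end{proof}

\subsection{Prescribing intersections with the cone}
Given $0<r_1<\dots<r_N$, put $r_0=0$ and $r_{N+1}=\infty$. Let $\cK(r_1,\dots,r_N)$ be the set of admissible $u$ on $[0,1]$ such that
\begin{itemize}
\item $u(\cdot,0)=\kappa r$, and each $w(\cdot,t)$ changes sign at most $N$ times;
\item $(-1)^iw(\cdot,1)\ge0$ on $(r_i,r_{i+1})$ for $0\le i\le N$.
\end{itemize}
This set is compact by Proposition \ref{tip}. By analyticity, its elements have exactly $N$ sign changes at $t=1$.

\begin{prop}\label{nonempty}
The set $\cK(r_1,\dots,r_N)$ is not empty.
\end{prop}
\begin{proof}
\emph{Step 1: a family of solutions.} Put $\xi_{N+1}=2r_N$ and $D=\{\xi:0<\xi_1<\dots<\xi_N<\xi_{N+1}\}$. For $\xi\in D$ define
\[
u_\xi(r,0)=\begin{cases}
\kappa\xi_1,&r\le\xi_1,\\
\kappa r\,\big(\min\{r/\xi_i,\ \xi_{i+1}/r,\ M\}\big)^{(-1)^i},&\xi_i\le r\le\xi_{i+1},\ 1\le i\le N,\\
\kappa r,&r\ge\xi_{N+1}.
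\end{cases}
\]
These functions are uniformly Lipschitz and extend continuously to $\xi\in\bar D$. They satisfy $ru_r/u\in\{0,1,2\}$ almost everywhere, so $0\le uu_r\le\Lambda r$. The function $w_\xi(\cdot,0)$ changes sign exactly at $\xi_1,\dots,\xi_N$.

By standard theory \cite{LSU}, \eqref{profile} has a unique maximal solution $u_\xi$ with these data, and it depends continuously on $\xi\in D$. The maximum principle preserves $u_r\ge0$. The solution continues as long as $u_\xi(0,t)$ stays away from $0$.

We check the upper bound in \eqref{grad}. By mollifying $u^2$ as a function of $r^2$, we may assume that the data are smooth. The function $Z=uu_r$ satisfies
\[
Z_t=\frac{Z_{rr}}{1+u_r^2}+\frac{2u_r(u_r^2-Z_r)(Z_r+1)}{u(1+u_r^2)^2}+\frac{p-1}{r^2}(rZ_r-Z).
\]
It vanishes at $r=0$, and $Z/r\to\kappa^2<\Lambda$ as $r\to\infty$. At a first point of contact with $\Lambda(r+\sqrt{t+\eps})$ we would have $Z_r=\Lambda$, $Z_{rr}\le0$, and
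\[
\frac\Lambda{2\sqrt{t+\eps}}\le Z_t\le\frac{2(\Lambda+1)}Z\le\frac4{\sqrt{t+\eps}}.
\]
This is impossible because $\Lambda>8$. So $u_\xi$ is admissible.

Let $\Omega\subset D\times[0,\infty)$ be the relatively open set of $(\xi,T)$ such that $u_\xi$ exists on $[0,T]$. Define $\Phi:\Omega\to\R^N$ by
\[
\Phi_i(\xi,T)=w_\xi\big(\sqrt{1+T}\,r_i,\,T\big).
\]
The only zero of $\Phi(\cdot,0)$ is $\xi=(r_1,\dots,r_N)$. Near it, $\Phi_i=\kappa r_i\big((r_i/\xi_i)^{(-1)^i}-1\big)$. So $\Phi(\cdot,0)$ has degree $\pm1$.

If $\Phi(\xi,T)=0$ with $T>0$, then by Lemma \ref{sturm} the $N$ prescribed zeros are simple and there are no others. Thus $w_\xi(\cdot,t)$ changes sign exactly $N$ times for every $t\le T$.

\emph{Step 2: the zeros of $\Phi$ with bounded $T$ form a compact subset of $\Omega$.} Let $(\xi^l,T_l)\to(\xi,T)\in\bar D\times[0,\infty)$ be zeros of $\Phi$, with solutions $u^l$.

If $T=0$, equicontinuity shows that $w_\xi(\cdot,0)$ vanishes at every $r_i$. So $\xi=(r_1,\dots,r_N)$ and $(\xi,0)\in\Omega$.

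Let $T>0$. Rescale $T_l$ to $1$ and apply Proposition \ref{tip}. A subsequence converges to an admissible $u$ on $[0,T]$, with initial data $u_\xi(\cdot,0)$ and $u(0,t)\ge c\sqrt t$. By analyticity, $w(\cdot,T)$ changes sign $N$ times. If $\xi_1>0$, then by Lemma \ref{sturm} so does $w(\cdot,0)$. Hence $\xi\in D$ and $(\xi,T)\in\Omega$.

It remains to exclude $\xi_1=0$. Let $i$ be the largest index with $\xi_i=0$. Then $u(r,0)=\kappa'r$ on some interval $[0,\varrho]$, where $\kappa'=\kappa M^{(-1)^i}$. Also $\abs{u(r,t)-u(r,0)}\le C\sqrt t$. Parabolic blow-ups of $u$ at the origin therefore subconverge to a solution satisfying the hypotheses of Lemma \ref{blowup}. By a diagonal argument, $t^{-1/2}u(\sqrt t\,\cdot,t)\to U_a$ along some sequence $t\to0$, with $m(a)=\kappa'$. By \eqref{M}, $\kappa'=\kappa M$ and $U_a>\kappa r$.

We also have $w\ge\kappa(M-1)r-C\sqrt t$ for $r\le\varrho$. So there is a small $t_*>0$ such that $w>0$ on the compact set
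\[
\big([0,\varrho]\times\{t_*\}\big)\cup\big(\{\varrho\}\times[0,t_*]\big).
\]
The same holds for $w^l$ when $l$ is large. Then $w^l(\cdot,t_*)$ takes $N$ alternating signs in $r>\varrho$, beginning with $-$. The first path given by Lemma \ref{sturm} cannot cross $r=\varrho$. It follows that $w^l(\cdot,0)$ changes sign $N$ times in $[\varrho,\infty)$. This is false, since $\xi_1^l<\varrho$.

\emph{Step 3.} By homotopy invariance of the degree, $\Phi(\cdot,T)$ has a zero $\xi(T)$ for every $T$. The rescaled solutions $T^{-1/2}u_{\xi(T)}(\sqrt T\,r,Tt)$ are admissible on $[0,1]$. As $T\to\infty$ their initial data tend uniformly to $\kappa r$, and their zeros at time $1$ tend to the $r_i$. By Proposition \ref{tip}, a subsequence converges to an element of $\cK(r_1,\dots,r_N)$.
\end{proof}

\begin{prop}\label{limit}
Fix $r_1,\dots,r_N$, and let $\mathcal O$ be a neighborhood of $\cK(r_1,\dots,r_N)$ in $C^0_\loc$. Then $\cK(r_1,\dots,r_N,R)\subset\mathcal O$ for all large $R$.
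\end{prop}
\begin{proof}
Let $u$ be a limit of elements of $\cK(r_1,\dots,r_N,R)$ as $R\to\infty$. By Proposition \ref{tip}, applied with $N+1$, it is admissible. It has the required signs at $t=1$, and each $w(\cdot,t)$ changes sign at most $N+1$ times. By precompactness, it suffices to show that $N+1$ sign changes never occur.

Suppose that they occur at time $t_2$, and put $\bar w=(-1)^{N+1}w$. The signs at $N+2$ alternating points persist for slightly earlier times. Beyond the last of these points, $\bar w\ge0$ at those times. By the strong maximum principle, $\bar w>0$ on $[R_1,\infty)\times[t_1,t_2]$ for some $R_1$ and some $0<t_1<t_2$.

By Proposition \ref{pseudo}, $u_r\to\kappa$ as $r\to\infty$, uniformly in $t$. Put $\beta_0=(1+\kappa^2)/4$. Let $G_{\beta,\tau}=e^{-\beta r^2/(t-\tau)}$ for $t>\tau$, extended by $0$ for $t\le\tau$. Substituting it into \eqref{weq} leaves the error
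\[
\frac{\beta r^2}{(t-\tau)^2}\Big(1-\frac\beta{\beta_0}+o(1)\Big)G_{\beta,\tau}\qquad(r\to\infty).
\]
Fix $t_*\in(t_1,t_2)$, and choose $\beta_2<\beta_0<\beta_1$ with $\beta_1/(1-t_1)<\beta_2/(1-t_*)$. For $c,C>0$, the function $cG_{\beta_1,t_1}-CG_{\beta_2,t_*}$ is a subsolution on $[R_2,\infty)\times[t_1,1]$, where $R_2\geq R_1$ is large and independent of $c$ and $C$. It vanishes at $t=t_1$. On $r=R_2$ it lies below $\bar w$ for $t\le t_2$ if $c$ is small, and for $t\ge t_2$ if $C$ is large.

The maximum principle now gives $\bar w(r,1)>0$ for large $r$. This contradicts $(-1)^Nw(\cdot,1)\ge0$ on $(r_N,\infty)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
Let $\mathcal Y$ be the closure in $C^0_\loc$ of the set of admissible solutions on $[0,1]$ with initial data $\kappa r$. It is a compact metrizable space. Let $\mathcal Y_N\subset\mathcal Y$ be the open set on which $u(0,t)>0$ for $t\in[\frac1N,1]$ and $w(\cdot,1)$ changes sign at least $N$ times. Note that $\cK(r_1,\dots,r_N)\subset\mathcal Y_N$.

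Start with $r_1=1$ and $\mathcal O_0=\mathcal Y$. By Proposition \ref{limit} we can inductively choose $r_N$ and open sets $\mathcal O_N$ with
\[
\cK(r_1,\dots,r_N)\subset\mathcal O_N\subset\overline{\mathcal O_N}\subset\mathcal O_{N-1}\cap\mathcal Y_N.
\]
These sets are nonempty by Proposition \ref{nonempty}, so there is $u\in\bigcap_N\overline{\mathcal O_N}$. It is positive for $t>0$, so it defines a smooth MCF coming out of $\cC$. The function $w(\cdot,1)$ changes sign infinitely often. By Lemma \ref{sturm}, so does $w(\cdot,t)$ for every $t>0$.

We claim that $u(0,t)=o(\sqrt t)$. Otherwise, Lemma \ref{blowup} and Theorem \ref{tangent} show that the rescaled profiles $\tilde u(\cdot,s)$ converge to some $U_a$ as $s\to-\infty$. The function $\tilde w=\tilde u-\kappa r$ is bounded, tends to $0$ uniformly as $r\to\infty$, and solves
\[
\tilde w_s=\frac{\tilde w_{rr}}{1+\tilde u_r^2}+\Big(\frac{p-1}r+\frac r2\Big)\tilde w_r+\Big(\frac{q-1}{\kappa r\tilde u}-\frac12\Big)\tilde w.
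\]
Choose $R$ such that $U_a(R)\neq\kappa R$ and the last coefficient is at most $-\frac14$ for $r\ge R$. For $s\ll0$ the sign of $\tilde w(R,s)$ is fixed. Comparing with $Ce^{-(s-s_0)/4}$ and letting $s_0\to-\infty$, we find that $\tilde w(\cdot,s)$ does not change sign on $[R,\infty)$. It has finitely many zeros in $[0,R]$ by analyticity. This contradicts the previous paragraph and proves the claim.

At $r=0$, one principal curvature of $\Sigma_t$ has absolute value $1/u(0,t)$. So $t\sup\abs A^2\to\infty$. A tame flow has $t\sup\abs A^2$ bounded as $t\to0$, by Proposition \ref{pseudo}.
\end{proof}

\appendix
\section{The ODE Lemma}\label{ode}
The facts below are largely known; see \cite{AIC,Hel,IlmLect,SN}. The monotone quantity in the proof of (3) appears in \cite{SN}.

\begin{lem}\label{odelemma}
Let $U_a$ solve \eqref{shoot}.
\begin{enumerate}
\item $U_a$ is defined on $[0,\infty)$, with $U_a'>0$ for $r>0$ and $U_a\ge a\sqrt{1+r^2/(2p)}$. Both $U_a/r$ and $U_a'$ converge at infinity, locally uniformly in $a$, to a continuous function $m(a)\ge a/\sqrt{2p}$. The self-expander $\Sigma_a$ is asymptotic to the cone of slope $m(a)$.
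\item If $p=1$, then $m(a)\to\infty$ as $a\to0$.
\item Let $p\ge2$ and $p+q\le7$. As $a\to0$, we have $m(a)\to\kappa$ and $U_a\to\kappa r$ locally uniformly, and the number of sign changes of $U_a-\kappa r$ tends to infinity. There are $a_j\to0$ with $m(a_j)=\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $B=(2p+r^2)U'-rU$. Then $B(0)=0$ and $B'(0)=2(q-1)/a>0$. At a positive zero of $B$ we have $U-rU'=2pU'/r$. There \eqref{shoot} gives $U''>U'/r$, and so $B'>0$. Hence $B>0$ for $r>0$, which gives both lower bounds.

The function $y=U-rU'$ satisfies
\[
y'=-r(1+U'^2)\Big(\frac y2+\frac{q-1}U-\frac{p-1}rU'\Big).
\]
So $y\ge-2(q-1)/a$. Since $(U/r)'=-y/r^2$, the solution is global, and $U/r$ and $U'$ are bounded on $[1,\infty)$. The equation for $y$ then bounds $y$ above. Thus $\abs{U/r-m}+\abs{U'-m}\le C/r$, locally uniformly in $a$. In particular $\sqrt t\,\Sigma_a$ comes out of the cone, and Proposition \ref{pseudo} gives the smooth asymptotics.

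(2) For $p=1$ we have $y\le a$, so $m(a)\ge(U_a(r)-a)/r$ for every $r>0$. As $a\to0$, $a^{-1}U_a(a\,\cdot)$ converges to the profile $\mathcal A$ of a catenoid, and $\sup(\mathcal A(r)-1)/r=\infty$.

(3) Let $(\varrho,\vartheta)$ be polar coordinates in the profile plane, and let $\psi$ be the angle from the radial direction to the tangent. Put $g=\cos^{p-1}\vartheta\,\sin^{q-1}\vartheta$. With $\log\varrho$ as the variable, \eqref{shoot} becomes
\[
\dot\vartheta=\tan\psi,\qquad\dot\psi=-\Big(n+\frac{\varrho^2}2\Big)\tan\psi+\frac{g'}g.
\]
Hence $J=g\cos\psi$ satisfies $\dot J=(n+\varrho^2/2)\,g\sin\psi\tan\psi\ge0$. The maximum of $J$ is attained only at $(\vartheta,\psi)=(\arctan\kappa,0)$.

As $a\to0$, the profile scaled by $1/a$ converges to the corresponding minimal profile. The latter solves the autonomous system obtained by deleting $\varrho^2/2$. By LaSalle's principle it tends to the rest point $(\arctan\kappa,0)$. The eigenvalues there solve $\mu^2+n\mu+2(n-1)=0$ and are not real for $n\le6$. So the minimal profile crosses the cone transversally infinitely often, and the number of sign changes of $U_a-\kappa r$ tends to infinity.

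Moreover, given $\eps>0$ there is $R$ such that, for small $a$, we have $J\ge\max J-\eps$ at $\varrho=Ra$, and hence for all $\varrho\ge Ra$. This gives $m(a)\to\kappa$ and $U_a\to\kappa r$.

Finally, the zeros of $U_a-\kappa r$ are simple, since $\kappa r$ solves the same ODE. By (1), their number is finite and locally constant wherever $m(a)\neq\kappa$. So $m-\kappa$ vanishes at arbitrarily small $a$.
\end{proof}

\end{document}
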